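# Pulsating stars: time-periodic solutions of the Euler–Poisson equations with a physical vacuum boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the inviscid Euler–Poisson equations have exact time-periodic classical solutions, with a moving physical vacuum boundary, arbitrarily close to the Lane–Emden stars. For an isentropic gas and almost every $\gamma>4/3$, the fundamental radial mode and all but finitely many overtones continue to nonlinear pulsations, for a set of amplitudes of density one at zero. For a stratified polytrope of any index $0<\alpha<5$ and almost every $\gamma$, every oscillatory radial mode does. These solutions exist for all time, stay near equilibrium and never form shocks.

## 1. Introduction

### The problem

A self-gravitating ideal gas with adiabatic exponent $\gamma>1$ obeys

$$\rho_t+\operatorname{div}(\rho\mathbf v)=0,\quad \rho(\mathbf v_t+\mathbf v\cdot\nabla\mathbf v)+\nabla\mathsf p=-\rho\nabla\mathsf U,\quad \Delta\mathsf U=\rho,\quad (\partial_t+\mathbf v\cdot\nabla)(\mathsf p\rho^{-\gamma})=0 .$$

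The gas fills a bounded region that moves with the flow. Its boundary is a *physical vacuum* if the squared sound speed $\gamma\mathsf p/\rho$ vanishes there with finite nonzero normal derivative.

For $0<\alpha<5$, let $w$ solve the Lane–Emden equation $w''+2w'/x+w^\alpha=0$ with $w(0)=1$, $w'(0)=0$. It has a first zero $R$, and $M:=-w'/x>0$ on $[0,R]$; see [3]. Up to scaling, the Lane–Emden star of index $\alpha$ is the equilibrium $\rho=w^\alpha$, $\mathsf p=w^{\alpha+1}/(\alpha+1)$. It is *isentropic* when $\gamma=1+1/\alpha$, which is the setting of Luo, Xin and Zeng [17].

In a radial motion, let the shell with equilibrium radius $x$ be at radius $x\xi(t,x)$. Put $J=\xi^2(\xi+x\xi_x)$. Then $\rho=w^\alpha/J$, $\mathsf p=w^{\alpha+1}J^{-\gamma}/(\alpha+1)$, and the free boundary problem becomes

$$\xi_{tt}+\frac{\xi^2}{(\alpha+1)xw^\alpha}\,\partial_x\big(w^{\alpha+1}J^{-\gamma}\big)+\frac{M}{\xi^2}=0,\qquad 0<x<R. \tag{1}$$

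Linearizing at $\xi=1$ gives Eddington's pulsation equation [5]:

$$-\frac{\gamma}{(\alpha+1)x^4w^\alpha}\big(x^4w^{\alpha+1}\varphi'\big)'+(3\gamma-4)M\varphi=\omega^2\varphi .$$

Its eigenvalues are $\omega_0^2<\omega_1^2<\cdots$, all positive if $\gamma>4/3$. We normalize the eigenfunctions by $\varphi_n(R)=1$. The question is whether these linear pulsations survive in the nonlinear equation.

### Previous results

Local well-posedness with a physical vacuum is due to Coutand–Shkoller [4] and Jang–Masmoudi [13]; see also Ifrim–Tataru [10]. With self-gravity it is due to Luo–Xin–Zeng [17] and Gu–Lei [6]. The stability theorems for Lane–Emden stars [19, 16] control an energy distance and do not give global classical solutions. The global solutions of Hadžić–Jang [7] expand forever.

The best results on pulsations hold on finite time intervals. For $\gamma\in\{2,\frac32,\frac43,\frac54\}$, Makino [18] constructed solutions that follow a linear pulsation on $[0,T]$ when the amplitude is below some $\epsilon_0(T)$. Jang [12] proved long-time validity of this approximation without the arithmetic restriction on $\gamma$. Existence of exactly periodic solutions is recorded as open in [9], even for a one-dimensional model.

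Periodic solutions are known in other settings. The equations reduce to an ODE for the uniform-density model $\alpha=0$, and for a model with a cosmological constant [22]. Temple and Young [21] treat one-dimensional non-isentropic flow without gravity or vacuum. In the opposite direction, non-constant small periodic waves in a one-dimensional isentropic gas break down [15]. To my knowledge, no time-periodic solution of (1) near equilibrium, other than static ones, was known for any $\alpha>0$.

### The result

**Definition.** Suppose $\omega_n^2>0$. Mode $n$ *persists* at $(\alpha,\gamma)$ if there is a measurable set $\mathcal C\subset(0,1)$ with $|\mathcal C\cap(0,\delta)|/\delta\to1$ as $\delta\to0$, such that for each $\epsilon\in\mathcal C$ equation (1) has a solution with the following properties.

1. It is even and periodic in $t$, with least period $2\pi/\omega$, and $\xi(0,R)=1+\epsilon$.
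2. One has $\omega=\omega_n+O(\epsilon^{4/5})$ and
$$\xi=1+\epsilon\,\varphi_n(x)\cos\omega t+O(\epsilon^{9/5})\quad\text{in }C^1(\mathbb R\times[0,R]).$$
3. The function $\xi(t,|\mathbf x|)$ is $C^\infty$ for $|\mathbf x|<R$. It and all its time derivatives are $C^{1,1}$ for $|\mathbf x|\le R$. The boundary is a physical vacuum at all times.

**Theorem 1.**

**(A) Isentropic stars.** There is $n_*$ such that, for almost every $\gamma>6/5$ and $\alpha=1/(\gamma-1)$, mode $n$ persists whenever $\omega_n^2>0$ and either $n=0$ or $n\ge n_*$. In particular, the fundamental mode persists for almost every $\gamma>4/3$.

**(B) Fixed star.** For every $\alpha\in(0,5)$ and almost every $\gamma>1$, every mode with $\omega_n^2>0$ persists.

**(C) Fixed gas.** For every $\gamma>4/3$ there is $n_*(\gamma)$ such that, for almost every $\alpha\in(0,5)$, every mode $n\ge n_*(\gamma)$ persists.

Part (B) includes Eddington's standard model $\alpha=3$, and part (C) includes the monatomic gas $\gamma=5/3$. The exceptional null sets come from small divisors. The theorem does not decide any individual pair $(\alpha,\gamma)$, and it does not address stability of the pulsations.

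### Method

Equation (1) is quasilinear and singular at both endpoints. Its coefficients have only finite regularity at the surface unless $\alpha$ is an integer.

We solve simultaneously for the motion and for coordinates in which its sound rays are straight lines. Up to errors that vanish at a solution, the linearized system is then triangular. Its two diagonal blocks are wave operators built from Jacobi operators, one of them with a bounded potential. We invert them in spaces that require only two unweighted spatial derivatives, and conclude by a Nash–Moser iteration.

Several ingredients are borrowed. The variable $y$ of §2 is Makino's [18]. The estimate on products of small divisors follows Berti–Bolle [2]. Section 6 uses Alinhac's good unknown [1] and Zehnder's approximate inverses [23]. Straightening a principal part in a periodic problem appears, for example, in [11].

## 2. Function spaces and the equation

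Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $e(y)=y(1-y)$ and $D=e\,\partial_y$. For a function $f(\theta,y)$ on $\mathbb T\times(0,1)$ and $i=0,1,2$, put

$$\|f\|_{i,s}=\sum_{l\le i}\ \sum_{j+k\le s}\sup|\partial_\theta^jD^k\partial_y^lf|,\qquad E_i=\{f:\|f\|_{i,s}<\infty\text{ for all }s\in\mathbb N\}.$$

In the variable $\log\frac y{1-y}$, the norm $\|\cdot\|_{0,s}$ is the ordinary $C^s$ norm on $\mathbb T\times\mathbb R$. The following facts come from the standard $C^s$ estimates [8] and the identity $\partial_yD=D\partial_y+e'\partial_y$.

**(E1)** The operators $\partial_\theta$ and $D$ preserve $E_i$, and $\partial_y$ maps $E_{i+1}$ to $E_i$. Multiplication by $e$ and $\int_0^y$ map $E_i$ to $E_{i+1}$. Each loses at most one in the index $s$.

**(E2)** $\|fg\|_{i,s}\lesssim\|f\|_{i,s}\|g\|_{i,0}+\|f\|_{i,0}\|g\|_{i,s}$.

**(E3)** Let $\mathfrak f(y,v)$ be a smooth $E_1$-valued function of $v$ in a compact box. Then $\|\mathfrak f(y,v(\theta,y))\|_{1,s}\lesssim1+\|v\|_{1,s}$ when $\|v\|_{1,0}$ is bounded.

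**(E4)** There are smoothing operators $\mathcal S_N$, $N\ge1$, preserving parity in $\theta$, with
$$\|\mathcal S_Nf\|_{i,s+r}\lesssim N^r\|f\|_{i,s},\qquad\|f-\mathcal S_Nf\|_{i,s}\lesssim N^{-r}\|f\|_{i,s+r}.$$
Hence the usual interpolation inequalities hold. To construct $\mathcal S_N$, identify $f$ with $\partial_y^if$ together with the traces $\partial_y^lf(\cdot,\frac12)$, $l<i$, and smooth these by convolution on $\mathbb T\times\mathbb R$ and $\mathbb T$.

We now change the space variable in (1). Set

$$\ell=\frac1\pi\int_0^Rw^{-1/2}dx,\qquad z=\frac1\ell\int_0^xw^{-1/2}dx,\qquad y=\sin^2\frac z2 .$$

Define $A(y)$ and $B(y)$ by $x=\sqrt y\,A$ and $\ell\sqrt w=\sqrt{1-y}\,B$.

**Lemma 2.** The functions $A,B,M$ are positive on $[0,1]$ and belong to $E_1$. They depend analytically on $\alpha\in(0,5)$ in each norm $\|\cdot\|_{1,s}$, and $\ell$ is analytic in $\alpha$.

*Proof.* Let $\alpha$ range over a small complex disc centred at a point of $(0,5)$. Away from the surface, $w$ is holomorphic in $(\alpha,x^2)$. Near the centre this follows by contraction from $w(x)=1-x^2\int_0^1s(1-s)w^\alpha(sx)\,ds$. There $y$ is a holomorphic function of $x^2$ with a simple zero. So only the surface needs attention.

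Near the surface, use $w$ as the independent variable and put $\eta=-1/w'$. Then

$$\frac{dx}{dw}=-\eta,\qquad\frac{d\eta}{dw}=\eta^3w^\alpha-\frac{2\eta^2}x .$$

The right sides are continuous up to $w=0$ and holomorphic in $(\alpha,x,\eta)$. Hence $R$, $\eta(0)$ and $\ell$ are holomorphic in $\alpha$. Picard iteration from $w=0$ extends $x$ and $\eta$ holomorphically, with bounded $w$-derivatives, to a sector $\{0<|w|<r_0,\ |\arg w|<1\}$.

We have $\ell(\pi-z)=\sqrt w\int_0^1s^{-1/2}\eta(sw)\,ds$. Therefore $1-y=w\,k(w)$, where $k$ and $k'$ are bounded and holomorphic, and $k(0)=\eta(0)^2/\ell^2$ is positive for real $\alpha$. By contraction we can solve $w=(1-y)/k(w)$ for $1-y$ in a smaller sector.

Thus $A$, $B=\ell k^{-1/2}$ and $M=1/(x\eta)$ are holomorphic in $(\alpha,y)$ there, and are bounded together with their $y$-derivatives. Cauchy's estimates in the sector bound all $D$-derivatives of these functions, uniformly in $\alpha$. ∎

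Put
$$t_*^2=\frac{(\alpha+1)\ell^2}\gamma,\quad g=t_*^2M,\quad K=\frac AB,\quad S=A^4B^{2\alpha+1},\quad \varpi=y^{3/2}(1-y)^\alpha .$$
Since $dx/dy=B/\sqrt y$, we have $x\partial_x=Ky\partial_y$ and $\ell^2wx^{-1}\partial_x=K^{-1}(1-y)\partial_y$. Also $x^4w^\alpha dx$ is a constant multiple of $\varpi S\,dy$.

With $\phi=\omega t$ and $\Omega=(\omega t_*)^2$, equation (1) reads

$$\Omega\,\xi_{\phi\phi}+\mathcal N(\xi)=0,\qquad \mathcal N(\xi)=g\,(\xi^{-2}-\xi^2J^{-\gamma})-K^{-1}\xi^2J^{-\gamma-1}(1-y)J_y . \tag{2}$$

Here

$$J=\xi^3+yK\xi^2\xi_y,\qquad(1-y)J_y=(1-y)(3+K)\xi^2\xi_y+D(K\xi^2\xi_y). \tag{3}$$

So $\mathcal N$ maps functions in $E_2$ near $1$ into $E_1$. Its linearization is

$$\mathcal N'(\xi)h=-\frac1{\varpi S}\,\partial_y\big(\varpi S\,e\,c^2h_y\big)+bh,\qquad c^2=\xi^4J^{-\gamma-1},\quad b=\mathcal N'(\xi)1. \tag{4}$$

To check this, vary (1). The variation of $J$ is $x^{-2}\partial_x(x^3\xi^2h)$. Then use $f(k(fh)')'=(kf^2h')'+f(kf')'h$ with $f=x^3\xi^2$ and $k=x^{-2}w^{\alpha+1}J^{-\gamma-1}$. At $\xi=1$ we have $b=(3\gamma-4)g$.

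## 3. Jacobi operators and the linear modes

### Regularity

In this subsection, let $\varpi=y^{a_0}(1-y)^{a_1}$ with $a_0,a_1$ in a compact subset of $(-1,5)$. Let $\mathcal J=-\varpi^{-1}\partial_y(\varpi e\,\partial_y)$. The Jacobi polynomials form a complete set of eigenfunctions in $L^2_\varpi$, so the closure of $\mathcal J$ on polynomials is self-adjoint. We need two cases [20, Ch. IV]:

- $\mathcal J_\alpha$, with $(a_0,a_1)=(\frac32,\alpha)$ and eigenvalues $(j+\beta)^2-\beta^2$, where $\beta=(2\alpha+5)/4$ and $j\ge0$.
- $\mathcal J_C=-(D+\frac12e')\partial_y$, with $a_0=a_1=-\frac12$ and eigenvalues $j^2$.

Functions of $y$ in $E_1$ lie in the domain of $\mathcal J$, as one sees by integrating by parts against polynomials. By density, every $\psi$ in the domain satisfies

$$\varpi e\,\psi_y=-\int_0^y\varpi\,\mathcal J\psi=\int_y^1\varpi\,\mathcal J\psi . \tag{5}$$

For $y\le\frac12$, write this as
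$$\psi_y=-(1-y)^{-a_1-1}\int_0^1r^{a_0}(1-ry)^{a_1}(\mathcal J\psi)(ry)\,dr .$$
There is a symmetric formula for $y\ge\frac12$. Dilations commute with $y\partial_y$, so

$$\|\psi_y\|_{i,s}\lesssim\|\mathcal J\psi\|_{i,s},\qquad i=0,1. \tag{6}$$

Write $\Box=\lambda\partial_\theta^2+\mathcal J$, with $\lambda$ in a bounded set.

**Lemma 3.** Let $V,f\in E_0$ with $\|V\|_{0,12}$ bounded. Let $\psi\in C^\infty(\mathbb T;\operatorname{Dom}\mathcal J)$ solve $(\Box+V)\psi=f$.

(a) Put $\nu_s=\|\psi\|_{C^s(\mathbb T;L^2_\varpi)}+\|f\|_{0,s}$. Then $\psi\in E_1$ and
$$\|\psi\|_{1,s}\lesssim\nu_{s+12}+\|V\|_{0,s+12}\,\nu_{12}.$$

(b) Suppose also that $V=\tilde b-\Box\sigma/\sigma$, where $\tilde b,\sigma,1/\sigma,f\in E_1$. Then $h=\psi/\sigma\in E_2$ and $\|h\|_{2,s}\lesssim\|h\|_{1,s}+\|\mathcal Jh\|_{1,s}$, with

$$\mathcal Jh=\sigma^{-1}f-\lambda h_{\theta\theta}-2\sigma^{-1}(\lambda\sigma_\theta h_\theta-e\,\sigma_yh_y)-\tilde bh. \tag{7}$$

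*Proof.* (a) Let $\zeta=(\varpi e)^{-1/2}$. Put $\mathcal B_0=L^2_\varpi$, and $\mathcal B_i=\zeta^{1-i/4}L^\infty$ for $1\le i\le4$. By (5), with Cauchy–Schwarz when $i=0$,
$$|\psi_y|\lesssim\zeta^{1-i/4}\|\mathcal J\psi\|_{\mathcal B_i},\qquad0\le i\le4 .$$
Since $\zeta^{1/4}$ is integrable, integration from the middle of the interval gives
$$\|\psi\|_{\mathcal B_{i+1}}\lesssim\|\mathcal J\psi\|_{\mathcal B_i}+\|\psi\|_{\mathcal B_0},\qquad0\le i\le3 .$$

Apply these bounds successively to the $\theta$-derivatives of $\psi$, using $\mathcal J\psi=f-\lambda\psi_{\theta\theta}-V\psi$ and the product estimate in $\theta$. Each of the five steps costs two $\theta$-derivatives. So $\psi$ and $\psi_y$ are bounded in $C^s(\mathbb T;L^\infty)$ by a multiple of $\nu_{s+10}+\|V\|_{0,s+10}\nu_{10}$.

Multiplying the equation by $e$ gives
$$D^2\psi=(a_1y-a_0(1-y))D\psi+e(\lambda\psi_{\theta\theta}+V\psi-f).$$
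This reduces the number of $D$'s in any derivative of $\psi$ without raising its total order. Hence
$$\|\psi\|_{0,s}\lesssim\|(\psi,\psi_y)\|_{C^s(\mathbb T;L^\infty)}+\|V\psi-f\|_{0,s-2},$$
where the last term is absent for $s<2$. By (E2) and induction on $s$, the previous bound holds for $\|\psi\|_{0,s}$. Now apply (6) with $i=0$.

(b) Formula (7) is the product rule. Its right side is in $E_1$, because $h\in E_1$ and $e\sigma_yh_y\in eE_0\subset E_1$. Apply (6) with $i=1$. ∎

### Eigenvalues

From now on $\varpi=y^{3/2}(1-y)^\alpha$ again, and $\Box=\lambda\partial_\theta^2+\mathcal J_\alpha$. For real $V=V(y)\in E_0$, let $\mu_j(\alpha,V)$, $j\ge0$, be the eigenvalues of $\mathcal J_\alpha+V$.

**Lemma 4.** These eigenvalues are simple, and no eigenfunction vanishes at $y=1$. They are analytic along curves $(\alpha,V)$ that are analytic with values in $(0,5)\times L^\infty$. For $\alpha,\alpha'$ in a compact subinterval of $(0,5)$ and $V,V'$ bounded in $L^\infty$,

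$$\mu_j(\alpha,V)=(j+\beta)^2+O(1), \tag{8}$$

$$|\mu_j(\alpha,V)-\mu_j(\alpha',V')|\le C(1+j)|\alpha-\alpha'|+\|V-V'\|_\infty. \tag{9}$$

*Proof.* Eigenfunctions lie in $E_1$ by Lemma 3. By (5), they satisfy $|\psi_y(y)|\le C\sup_{[y,1]}|\psi|$ near $y=1$. So $\psi(1)=0$ forces $\psi=0$, and the eigenvalues are simple. The min–max principle gives (8), and gives (9) when $\alpha=\alpha'$.

Multiplication by $(\varpi\sqrt e)^{1/2}$ maps $L^2_\varpi$ unitarily onto $L^2((0,\pi),dz)$. By [20, (4.24.2)], it turns $\mathcal J_\alpha+\beta^2$ into
$$-\partial_z^2+\frac1{2\sin^2(z/2)}+\frac{\alpha^2-\frac14}{4\cos^2(z/2)} .$$
Since $\alpha>0$, Hardy's inequality shows that the associated form is closed on $H^1_0(0,\pi)$. This space contains the transformed, normalized Jacobi eigenfunctions $\mathsf e_j$, so the form defines the same operator. Analyticity follows from [14, Ch. VII, §4].

For fixed $V$ and a normalized eigenfunction $\psi_j$, first-order perturbation theory gives
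$$\partial_\alpha\mu_j=\mathfrak q(\psi_j),\qquad\mathfrak q(\psi)=\frac\alpha2\int_0^\pi\frac{\psi^2}{\cos^2(z/2)}\,dz-\beta\int_0^\pi\psi^2dz .$$
Taking $V=0$ shows that $\mathfrak q(\mathsf e_j)=j$. Hence $\int\mathsf e_j^2/\cos^2(z/2)\lesssim1+j$.

Write $\psi_j=\sum_ic_i\mathsf e_i$. The eigenvalue equation and (8) give
$$\sum_i\big((i+\beta)^2-(j+\beta)^2\big)^2c_i^2\le C,$$
so $\sum_{i\ne j}(i+\beta)^2c_i^2\le C$. Thus $\psi_j-c_j\mathsf e_j$ is bounded in $H^1_0$. Hardy's inequality now gives $|\mathfrak q(\psi_j)|\lesssim1+j$, which proves (9). ∎

### Nondegenerate modes

Let $\tau\mapsto(\alpha,\gamma)\in(0,5)\times(1,\infty)$ be an analytic curve on an open interval. By (4),

$$\mathcal N'(1)=(\sigma^\circ)^{-1}(\mathcal J_\alpha+V^\circ)\sigma^\circ,\qquad\sigma^\circ=\sqrt S,\qquad V^\circ=(3\gamma-4)g-\mathcal J_\alpha\sigma^\circ/\sigma^\circ\in E_0 .$$

By Lemmas 2 and 4, the eigenvalues $\mu_j(\tau):=\mu_j(\alpha,V^\circ)=t_*^2\omega_j^2$ are analytic in $\tau$.

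Call mode $n$ *nondegenerate* along the curve if $\mu_n$ is not constant and
$$\mu_j-k^2\mu_n\not\equiv0\qquad\text{for all }j\ge0,\ k\in\{0,2,3,\dots\}.$$

**Theorem 5.** A nondegenerate mode $n$ persists for almost every $\tau$ with $\mu_n(\tau)>0$.

*Proof of Theorem 1, assuming Theorem 5.* There are countably many modes, so it suffices to check nondegeneracy of each mode in question. Each of the three curves contains points with $\gamma>4/3$, where every $\mu_j$ is positive. This settles the case $k=0$ and the case $j=n$.

*The fundamental mode in (A).* At $\gamma=4/3$ the ground state is constant, and $\mu_0=0<\mu_j$ for $j\ge1$. So $\mu_0$ is not constant and $\mu_j\not\equiv k^2\mu_0$.

*High modes in (A) and (C).* Let $\Delta_j$ be the increment of $\sqrt{\mu_j}$ between the points $\alpha=1$ and $\alpha=2$ of the curve. By (8), $\Delta_j\to\frac12$. Choose $n_*$ so that $\frac13<\Delta_j<\frac23$ for $j\ge n_*$, and let $n\ge n_*$. Then $\mu_n$ is not constant. If $\mu_j\equiv k^2\mu_n$ with $k\ge2$, then $j>n$ and $\Delta_j=k\Delta_n>\frac23$, a contradiction.

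*All modes in (B).* The operator depends on $\gamma$ only through the potential $\vartheta\ell^2M$, where $\vartheta=(\alpha+1)(3-4/\gamma)$. Each $\mu_j$ extends analytically to all $\vartheta\in\mathbb R$, with derivative at least $\ell^2\min M>0$. So $\mu_n$ vanishes at some real $\vartheta$. By simplicity, no other $\mu_j$ vanishes there. ∎

The rest of the paper proves Theorem 5. Fix a nondegenerate mode $n$. All but countably many $\tau_0$ with $\mu_n(\tau_0)>0$ satisfy, for all integers $j,k\ge0$,
$$\mu_n'\ne0,\qquad k^2\mu_n\ne\mu_j\quad(k\ne1),\qquad k^2\mu_n\ne j^2\quad(k\ne0).$$
It suffices to prove the theorem on a neighbourhood of each such $\tau_0$.

Given a number $\lambda$ and a potential $\bar V(y)$, the *divisors of order $k$* are the numbers
$$\lambda k^2-\mu_j(\alpha,\bar V)\quad(k\ne1),\qquad\lambda k^2-j^2\quad(k\ne0),\qquad j\ge0 .$$

**Lemma 6.** There are a compact interval $I$ with $\tau_0$ in its interior, on which $\mu_n>0$, and a constant $c_0>0$, with the following properties.

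(a) Let $\lambda(\tau)$ and $\bar V(\tau)$ be defined on a subset of $I$. Suppose that $\lambda-\mu_n$ and $\bar V-V^\circ$ have supremum and Lipschitz constant at most $c_0$, the latter as an $L^\infty$-valued map. Then the divisors of order $0$ have modulus at least $c_0$. For $k\ge1$ and $\kappa<c_0/2$, the set of $\tau$ at which some divisor of order $k$ has modulus below $2\kappa k^{-1/2}$ has measure at most $C\kappa k^{-3/2}$.

(b) The eigenfunction $\varphi=\varphi_n$ of $\mathcal N'(1)$, with $\varphi|_{y=1}=1$, is Lipschitz on $I$ in every norm $\|\cdot\|_{2,s}$.

*Proof.* (a) Start with an interval on which $\mu_n$ and $|\mu_n'|$ are bounded below, and take $c_0$ small. A divisor of order $k\ge1$ can have modulus below $1$ only if $j\le Ck$.

By (9), there is $k_0$ such that, for $k>k_0$ and $j\le Ck$, all difference quotients of the divisor in $\tau$ have modulus $\gtrsim k^2$. So each such divisor is below $2\kappa k^{-1/2}$ on a set of diameter $\lesssim\kappa k^{-5/2}$. Summing over $j$ proves the claim for $k>k_0$.

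By the choice of $\tau_0$, we can shrink $I$ and $c_0$ so that all divisors of order $k\le k_0$ have modulus at least $c_0$.

(b) By Lemma 3, the $L^2$-normalized eigenfunctions are bounded in $E_2$, uniformly on $I$. Their values at $y=1$ stay away from zero, by Lemma 4 and Arzelà–Ascoli. So $\varphi$ is uniformly bounded in $E_2$.

The difference $h=\varphi(\tau)-\varphi(\tau')$ satisfies $(\mathcal N'(1)-\mu_n)h=O(|\tau-\tau'|)$ in $E_1$, with the operator taken at $\tau$. By the spectral gap and Lemma 3, the part of $h$ orthogonal to $\varphi(\tau)$ in $L^2_{\varpi S}$ is $O(|\tau-\tau'|)$ in $E_2$. The condition $h(1)=0$ bounds the remaining part. ∎

## 4. Acoustic coordinates as unknowns

### The enlarged system

Rename the independent variables of (2) as $(\phi,Y)$. Our unknown is
$$U=(u,p,q,\Omega,\lambda)\in E_2\times E_2\times E_1\times\mathbb R^2,$$
with $u,q$ even and $p$ odd in $\theta$. It defines a change of coordinates $\Phi$ and a motion $\xi$ by

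$$(\phi,Y)=\Phi(\theta,y)=(\theta+p,\ y+eq),\qquad\xi\circ\Phi=1+\epsilon u .$$

For small $p,q$, the map $\Phi$ is $C^1$-close to the identity and preserves both boundary circles. So it is a diffeomorphism of $\mathbb T\times[0,1]$. We regard everything as a function of $(\theta,y)$, and $e$ means $e(y)$. With $\Lambda=\phi_\theta Y_y-\phi_yY_\theta$,

$$\partial_\phi=\Lambda^{-1}(Y_y\partial_\theta-q_\theta D),\qquad\partial_Y=\Lambda^{-1}(\phi_\theta\partial_y-p_y\partial_\theta). \tag{10}$$

By (4), the principal part of the linearization of (2) is the symmetric tensor $G=\Omega\,\partial_\phi\otimes\partial_\phi-c^2e(Y)\,\partial_Y\otimes\partial_Y$. In the coordinates $(\theta,y)$,

$$\begin{aligned}\Lambda^2G^{\theta\theta}&=\Omega Y_y^2-c^2e(Y)p_y^2,\\ \Lambda^2G^{\theta y}&=-\Omega\,e\,q_\theta Y_y+c^2e(Y)\phi_\theta p_y,\\ \Lambda^2G^{yy}&=\Omega e^2q_\theta^2-c^2e(Y)\phi_\theta^2 .\end{aligned}$$

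Define $\chi,F_1,F_2$ by

$$G=\chi\begin{pmatrix}\lambda+F_1&eF_2\\ eF_2&-e\end{pmatrix}, \tag{11}$$

and put
$$F_0=\Omega\,\partial_\phi^2u+\epsilon^{-1}\mathcal N(1+\epsilon u),\qquad F_3=u(0,1)-1,$$
where $\mathcal N$ acts in the variable $Y$. We shall solve
$$F(U):=(F_0,F_1,F_2,F_3)=0 .$$
The first equation is (2). The next two say that $G$ is proportional to the principal part of $\Box$. The last fixes the amplitude.

Since $\mathcal N(1)=0$, the map $F$ extends smoothly to $\epsilon=0$. There it vanishes at
$$U^\circ=(\varphi\cos\theta,\ 0,\ 0,\ \mu_n,\ \mu_n).$$
Write $W=U-U^\circ$.

### Mapping properties

A *local expression* is a function $\mathfrak f(\tau,\epsilon,y,v)$ that is smooth in $(\tau,\epsilon,v)$ with values in $E_1$. Here $v$ lists $\Omega$, $\lambda$ and finitely many derivatives $\partial_\theta^jD^k$ of $u,u_y,p,p_y,q$. We take $\epsilon$ and the entries coming from $p,q$ small, and the other entries bounded. All entries of $v$ lie in $E_1$, so local expressions lie in $E_1$. They are closed under products, $\partial_\theta$ and $D$.

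The functions $\chi,F_0,F_1,F_2$, and the coefficient $b$ in (4), are local expressions. This follows from (3) and three observations.

- The quantities $Y/y=1+(1-y)q$ and $(1-Y)/(1-y)=1-yq$ are local expressions near $1$. Hence so are $e(Y)/e$ and $\varpi(Y)/\varpi(y)$. The same holds for $Y_y=1+e'q+Dq$ and for $\Lambda$.
- If $f=f(y)\in E_1$, then $f(Y)$ is a local expression. Indeed, regard $f(y+eq)$ as a function of independent variables $(y,q)$. Its $q$-derivative is $\frac e{e(Y)}(Df)(Y)$, its $D$-derivative is $(1+e'q)\frac e{e(Y)}(Df)(Y)$, and its $y$-derivative is $(1+e'q)f'(Y)$. Now iterate. Lemma 2 supplies the smooth dependence on $\tau$ for $f=g,K,S$.
- By (10), $\partial_Yu$ is a local expression, and $\partial_\phi$ and $e(Y)\partial_Y$ preserve local expressions.

Thus $F$ takes values in $E_1^3\times\mathbb R$, with $F_0,F_1$ even and $F_2$ odd.

### Parameters and tame estimates

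Write $\epsilon=\delta\varsigma$ with $\delta$ small, and take $(\tau,\varsigma)\in I\times[\frac12,1]$ as parameters. Let $\|\cdot\|_s$ be the norm of index $s$ in the relevant space. For $f$ defined on any subset of the parameters, let $|f|_s$ be its supremum plus its Lipschitz constant, both measured in $\|\cdot\|_s$. Properties (E1)–(E4) carry over to these norms.

Below, $m\ge1$ is an integer independent of $s$, which we increase finitely many times. Constants may depend on $s$, $n$ and $I$. They never depend on $\delta$, $\kappa$, $U$ or the parameter subset.

Suppose $\delta+|W|_m$ is small. Taylor's formula, (E2), (E3) and Lemma 6(b) show that every local expression differs from its value at $(\epsilon,U)=(0,U^\circ)$ by $O(\delta+|W|_{s+m})$ in $|\cdot|_s$. In the same way,

$$|F(U)|_s\lesssim\delta+|W|_{s+m},\qquad|F'(U)Z|_0\lesssim|Z|_m, \tag{12}$$

and, for $|Z|_m$ small,

$$|F(U+Z)-F(U)-F'(U)Z|_0\lesssim|Z|_m^2. \tag{13}$$

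Let $\kappa>0$ be small. Call a linear map $L$, depending on $U$, *tame* if for some $m$ and all $s$

$$|Lf|_s\lesssim\kappa^{-m}\big(|f|_{s+m}+|W|_{s+m}|f|_m\big)\qquad\text{whenever }\delta+|W|_m\le\kappa^m. \tag{14}$$

This property survives an increase of $m$. Sums and compositions of tame maps are tame. The maps in (E1), and multiplication by local expressions on $E_1$, are tame.

### The linearized wave equation

Define
$$\sigma^2=\chi\,\Lambda\,S(Y)\frac{\varpi(Y)}{\varpi(y)},\qquad V=\frac b\chi-\frac{\Box\sigma}\sigma,\qquad\mathcal Lh=\chi\,\sigma^{-1}(\Box+V)(\sigma h).$$
Then $\sigma$ is a positive local expression and $V\in E_0$. At $(0,U^\circ)$ they equal $\sigma^\circ$ and $V^\circ$. Hence, in $E_0$,

$$|V-V^\circ|_s\lesssim\delta+|W|_{s+m}. \tag{15}$$

By the product rule,
$$\mathcal Lh=\chi\big[\Box h+2\sigma^{-1}(\lambda\sigma_\theta h_\theta-(D\sigma)h_y)\big]+bh .$$
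So $\mathcal L$ is a tame map from $E_2$ to $E_1$.

By (4), the operator $\Omega\partial_\phi^2+\mathcal N'(\xi)-b$ is in divergence form, with tensor $G$ and density
$$\varpi(Y)S(Y)\,d\phi\,dY=\chi^{-1}\sigma^2\varpi\,d\theta\,dy .$$
Inserting (11) gives

$$(\partial_uF_0)h=\mathcal Lh+\frac\chi{\varpi\sigma^2}\Big[\partial_\theta\big(\varpi\sigma^2(F_1h_\theta+F_2Dh)\big)+\partial_y\big(\varpi e\,\sigma^2F_2h_\theta\big)\Big]. \tag{16}$$

The last term lies in $E_1$, since $\varpi^{-1}\partial_y(\varpi e\,\cdot)$ is $D$ plus a polynomial in $y$.

## 5. Small divisors

Let $\bar V(y)$ be the $\theta$-average of $V$. Call $U$ *$\kappa$-nonresonant* if, for every $k\ge1$, all divisors of order $k$ formed from $(\lambda,\bar V)$ have modulus at least $\kappa k^{-1/2}$.

**Proposition 7.** Suppose $U$ is $\kappa$-nonresonant and $\delta+|W|_m\le\kappa^m$, with $m$ large and $\kappa$ small. Then the following maps, restricted to even functions, are bijections with tame inverses.

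(a) The map $\lambda\partial_\theta^2+\mathcal J_C$ from $E_2$ to $E_1$, on functions with mean zero for the measure $e^{-1/2}d\theta\,dy$.

(b) The map $(h,\dot\Omega)\mapsto\big(\mathcal Lh+\dot\Omega\,\partial_\phi^2u,\ h(0,1)\big)$ from $E_2\times\mathbb R$ to $E_1\times\mathbb R$.

*Proof.* It suffices to prove bijectivity and the estimates at each parameter value, with uniform constants. Indeed, if $L_1,L_2$ are the operators at two parameter values, then
$$L_1^{-1}f_1-L_2^{-1}f_2=L_1^{-1}\big[f_1-f_2+(L_2-L_1)L_2^{-1}f_2\big],$$
which gives the Lipschitz estimates with a larger $m$.

For (a), the eigenvalues are $j^2-\lambda k^2$ with $(j,k)\ne(0,0)$. Expand in eigenfunctions, use nonresonance, and apply Lemma 3 with $V=0$ and $\sigma=1$.

We prove (b) in three steps. Let $\psi^\circ=\sigma^\circ\varphi\cos\theta$. Let $\Pi$ act on the Fourier modes $k=\pm1$ as the $L^2_\varpi$-orthogonal projection onto $\sigma^\circ\varphi$, and as zero on the other modes. For even $\psi$, the function $\Pi\psi$ is a multiple of $\psi^\circ$. We first invert $\Box+V+\Pi$.

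**Step 1: products of divisors.** On the $k$th Fourier mode, $\Box+\bar V+\Pi$ acts as a self-adjoint operator $H_k$ on $L^2_\varpi$. Put $d_k=\|H_k^{-1}\|^{-1}$.

For $|k|\le1$ we have $d_k\gtrsim1$. This follows from (15), together with Lemma 6(a) for $k=0$ and the simplicity of $\mu_n$ for $k=\pm1$. For $|k|\ge2$ we have $d_k=\min_j|\lambda k^2-\mu_j(\alpha,\bar V)|$. Hence

$$d_k\gtrsim\kappa\langle k\rangle^{-1/2},\qquad\langle k\rangle=1+|k|. \tag{17}$$

We claim that

$$d_kd_l\gtrsim\kappa^3|k-l|^{-3/2}\qquad(k\ne l). \tag{18}$$

Let $r=|k-l|$ and $\bar k=\max(|k|,|l|)$, and let $C_1$ be a large constant. If $\bar k\le C_1r^{3/2}/\kappa$, then (17) gives $d_kd_l\gtrsim\kappa^2/\bar k$, and (18) follows.

Otherwise, $k$ and $l$ have the same sign and modulus at least $\bar k/2\ge2$. By (8),
$$d_k\ge\sqrt\lambda\,|k|\operatorname{dist}\big(\sqrt\lambda\,|k|-\beta,\mathbb Z\big)-C,$$
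and the same holds for $l$. The conditions $|\lambda r^2-j^2|\ge\kappa r^{-1/2}$ imply $\operatorname{dist}(\sqrt\lambda\,r,\mathbb Z)\gtrsim\kappa r^{-3/2}$. The shift $\beta$ cancels in the triangle inequality, so for $C_1$ large
$$d_k+d_l\ge\tfrac12\sqrt\lambda\,\bar k\operatorname{dist}(\sqrt\lambda\,r,\mathbb Z)-2C\gtrsim\bar k\,\kappa\,r^{-3/2}.$$
Use this for the larger of $d_k,d_l$ and (17) for the smaller. This proves (18).

**Step 2: inversion of $\Box+V+\Pi$.** Let hats denote Fourier coefficients in $\theta$, and put $v_k=d_k^{1/2}\hat\psi_k$. The equation $(\Box+V+\Pi)\psi=f$ becomes

$$v_k+(\mathcal Tv)_k=d_k^{1/2}H_k^{-1}\hat f_k,\qquad(\mathcal Tv)_k=d_k^{1/2}H_k^{-1}\sum_{l\ne k}\hat V_{k-l}\,d_l^{-1/2}v_l .$$

By (18), $\|(\mathcal Tv)_k\|\le\sum_lt_{k-l}\|v_l\|$, where $t_k=C\kappa^{-3/2}|k|^{3/4}\|\hat V_k\|_\infty$. Write $[v]_s=\sum_k\langle k\rangle^s\|v_k\|$. Since $V^\circ$ does not depend on $\theta$,
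$$[t]_s\lesssim\kappa^{-3/2}\|V-V^\circ\|_{0,s+2}.$$
By (15), $[t]_0\le\frac12$ once $m$ is increased and $\kappa$ is small. The convolution estimate
$$[\mathcal T^rv]_s\le(r+1)^s\big([t]_0^r[v]_s+r[t]_0^{r-1}[t]_s[v]_0\big)$$
then shows that the Neumann series converges in every norm, and
$$[(1+\mathcal T)^{-1}v]_s\lesssim[v]_s+[t]_s[v]_0 .$$

Together with (17), this gives a unique solution $\psi\in C^\infty(\mathbb T;\operatorname{Dom}\mathcal J_\alpha)$, with tame bounds in $C^s(\mathbb T;L^2_\varpi)$. Apply Lemma 3 with right side $f-\Pi\psi$. It shows that
$$T:=(\Box+V+\Pi)^{-1}$$
is tame from $E_0$ to $E_1$, and that $\sigma^{-1}T$ is tame from $E_1$ to $E_2$. By uniqueness, $T$ preserves real even functions.

**Step 3: the resonant mode.** Let $(f_0,f_3)$ be the data in (b). Put $\psi=\sigma h$ and $\mathfrak g=-\sigma\chi^{-1}\partial_\phi^2u\in E_1$. The problem is equivalent to finding real numbers $\dot\Omega$ and $a$ such that

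$$\psi=T(\sigma\chi^{-1}f_0)+\dot\Omega\,T\mathfrak g+a\,T\psi^\circ$$

satisfies $\Pi\psi=a\psi^\circ$ and $(\psi/\sigma)(0,1)=f_3$. This is a $2\times2$ linear system for $(\dot\Omega,a)$.

If $T\mathfrak g=T\psi^\circ=\psi^\circ$ and $\sigma=\sigma^\circ$, its matrix is $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. In general,
$$T\psi^\circ-\psi^\circ=-T\big[(V-V^\circ+\mu_n-\lambda)\psi^\circ\big],$$
and $\mathfrak g$ is a local expression that equals $\psi^\circ$ at $(0,U^\circ)$. So the matrix differs from the one above by $O(\kappa^{-m_1}(\delta+\|W\|_{m_1}))$, for some fixed $m_1$. For $m>m_1$ and small $\kappa$, it has a bounded inverse. This proves (b). ∎

## 6. An approximate inverse

**Proposition 8.** Under the hypotheses of Proposition 7, there is a tame linear map $\mathcal R(U)$, from the target space of $F$ to the space of unknowns, such that

$$|F'(U)\mathcal R(U)f-f|_0\lesssim\kappa^{-m}|F(U)|_m|f|_m. \tag{19}$$

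*Proof.* We first compute the effect of reparametrizing the coordinates. Let $X=P\partial_\theta+QD$, with $P\in E_2$ odd and $Q\in E_1$ even. Composing both $u$ and $\Phi$ with the flow of $X$ leaves the physical motion unchanged. It produces the variation

$$Z_X=\big(Pu_\theta+eQu_y,\ \ P\phi_\theta+eQp_y,\ \ Pq_\theta+QY_y,\ \ 0,\ 0\big).$$

By (E1) and (E2), $Z_X$ lies in $E_2\times E_2\times E_1\times\mathbb R^2$, has the required parities, and depends tamely on $(P,Q)$.

Under this variation the scalar $F_0$ changes by $XF_0$. The value $u(0,1)$ does not change, since $X$ vanishes at $(0,1)$. The tensor $G$ changes by its Lie derivative
$$X(G^{ij})-G^{kj}\partial_kX^i-G^{ik}\partial_kX^j,\qquad(X^\theta,X^y)=(P,eQ).$$
Insert (11), and put $\Theta=e'Q+2DQ-2eF_2Q_\theta$. The $yy$ component shows that $\chi$ changes by $X\chi-\Theta\chi$. The other two components give

$$\begin{aligned}F_1'(U)Z_X&=XF_1+(\lambda+F_1)(\Theta-2P_\theta)-2eF_2P_y,\\ F_2'(U)Z_X&=XF_2+P_y-(\lambda+F_1)Q_\theta+F_2(\Theta-P_\theta-DQ).\end{aligned} \tag{20}$$

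Now let $f=(f_0,f_1,f_2,f_3)$ be given. Use Proposition 7(b) to solve
$$\mathcal Lh+\dot\Omega\,\partial_\phi^2u=f_0,\qquad h(0,1)=f_3 .$$
For $i=1,2$, set $\tilde f_i=f_i-F_i'(U)(h,0,0,\dot\Omega,0)\in E_1$. Next we solve

$$\lambda(e'Q+2DQ-2P_\theta)-\dot\lambda=\tilde f_1,\qquad P_y-\lambda Q_\theta=\tilde f_2. \tag{21}$$

Take $Q=-\Psi_y$ and $P=\int_0^y\tilde f_2-\lambda\Psi_\theta$, with $\Psi\in E_2$ even. The second equation then holds identically, and the first becomes
$$(\lambda\partial_\theta^2+\mathcal J_C)\Psi=\frac{\tilde f_1+\dot\lambda}{2\lambda}+\int_0^y\partial_\theta\tilde f_2 .$$
Choose the constant $\dot\lambda$ so that the right side has mean zero, and apply Proposition 7(a).

Define
$$\mathcal R(U)f=(h,0,0,\dot\Omega,\dot\lambda)+Z_X .$$
This is a composition of tame maps. Note that $\lambda$ enters $F$ only through the term $-\lambda$ in $F_1$. By (16), (20) and (21), the error $F'(U)\mathcal R(U)f-f$ therefore consists of $XF_0$, the last term of (16), and the terms of (20) that contain $F_1$ or $F_2$.

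Each of these terms is a product in $E_1$ of a local expression and two other factors. One factor is some $F_i$, $\partial_\theta F_i$ or $DF_i$. The other is a tame linear function of $f$. This proves (19). ∎

## 7. The iteration

Fix $m$ so that (12), (13), (15), (19) and the estimate (14) for $\mathcal R$ all hold. For small $\delta$, define $\kappa$, $N_i$ and $\kappa_i$ by

$$\delta=\kappa^{101m},\qquad N_i=\kappa^{-(3/2)^i},\qquad\kappa_i=\kappa(1+2^{-i}).$$

Start with $U_0=U^\circ$ on $\mathcal G_0=I\times[\frac12,1]$. Given $U_i$ on $\mathcal G_i$, let $\mathcal G_{i+1}$ be the closed subset of $\mathcal G_i$ on which $U_i$ is $\kappa_i$-nonresonant. On $\mathcal G_{i+1}$ set

$$Z_i=\mathcal R(U_i)F(U_i),\qquad U_{i+1}=U_i-\mathcal S_{N_i}Z_i .$$

The smoothing acts as the identity on scalar components. Write $W_i=U_i-U^\circ$, and take each norm over the set on which its argument is defined.

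**Lemma 9.** If $\delta$ is small, then for every $i$

$$|F(U_i)|_0\le N_i^{-100m},\qquad|W_i|_{2m}\le\kappa^{2m}. \tag{22}$$

Moreover, for every $s$, with constants independent of $i$ and $\delta$,

$$|Z_i|_s\le C_sN_i^{-81m},\qquad|W_{i+1}|_s\le C_s\kappa^{81m}. \tag{23}$$

*Proof.* For $i=0$, (22) follows from (12). Assume (22) up to index $i$. Then the smallness condition in (14) holds at all these indices.

Put $\Gamma_l(s)=1+|W_l|_{s+2m}$. For $l\le i$, estimates (12) and (14) give
$$|F(U_l)|_{s+m}\lesssim\Gamma_l(s),\qquad|F(U_l)|_m\lesssim1,\qquad|Z_l|_s\lesssim N_l^m\Gamma_l(s).$$
By (E4), $\Gamma_{l+1}(s)\le C_sN_l^{3m}\Gamma_l(s)$. Since $\prod_{l<i}N_l\le N_i^2$, we obtain, for every $s$,
$$\Gamma_i(s)\le C_s^{\,i}N_i^{6m}\le C_s'N_i^{7m}.$$

The exponent here does not depend on $s$. So interpolation gives, for every $s$,
$$|F(U_i)|_s\lesssim|F(U_i)|_0^{9/10}\,|F(U_i)|_{10s}^{1/10}\lesssim N_i^{-89m}.$$
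Now (14) gives $|Z_i|_s\lesssim N_i^{m+7m-89m}=N_i^{-81m}$. Summing these bounds gives the second estimate in (23). For small $\kappa$, this implies the second estimate in (22) at index $i+1$.

Finally, by (13),
$$F(U_{i+1})=\big(1-F'(U_i)\mathcal R(U_i)\big)F(U_i)+F'(U_i)(1-\mathcal S_{N_i})Z_i+O(|Z_i|_m^2).$$
By (19), (12) and (E4),
$$|F(U_{i+1})|_0\lesssim N_i^{m-178m}+N_i^{-81m}|Z_i|_{82m}+N_i^{-162m}\lesssim N_i^{-162m}.$$
For small $\kappa$, this is at most $N_i^{-150m}=N_{i+1}^{-100m}$. ∎

On the compact set $\mathcal G(\delta)=\bigcap_i\mathcal G_i$, the sequence $U_i$ converges in every norm. Since $81/101>4/5$, its limit satisfies

$$F(U)=0,\qquad\|U-U^\circ\|_s\le C_s\,\epsilon^{4/5}\quad\text{for all }s. \tag{24}$$

## 8. Proof of Theorem 5

### The set of amplitudes

Fix $\varsigma$. By (15) and (23), Lemma 6(a) applies to the pair $(\lambda_i,\bar V_i)$ associated with each $U_i$. The first step of the iteration therefore removes a set of $\tau$ of measure $\lesssim\kappa\sum_kk^{-3/2}\lesssim\kappa$.

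Let $i\ge1$. By (9) and (23), a divisor of order $k$ changes by at most $Ck^2N_{i-1}^{-81m}$ between steps $i-1$ and $i$. For $k\le2^i$ and small $\kappa$, this is at most
$$\kappa2^{-i}k^{-1/2}=(\kappa_{i-1}-\kappa_i)k^{-1/2}.$$
So only orders $k>2^i$ can fail at step $i$. They remove a set of measure $\lesssim\kappa2^{-i/2}$. Summing over $i$ and integrating in $\varsigma$ gives

$$|\mathcal G_0\setminus\mathcal G(\delta)|\lesssim\kappa=\delta^{1/(101m)}.$$

Take $\delta=2^{-r}$ for all large integers $r$. Let $b_r(\tau)$ be the measure of $\{\varsigma\in[\frac12,1]:(\tau,\varsigma)\notin\mathcal G(2^{-r})\}$. By Fubini's theorem, $\int_I\sum_rb_r\,d\tau<\infty$. Hence $b_r(\tau)\to0$ for almost every $\tau\in I$. For each such $\tau$, the set

$$\mathcal C=\bigcup_r\{2^{-r}\varsigma:(\tau,\varsigma)\in\mathcal G(2^{-r})\}$$

has density one at $0$.

### The solutions

For $\epsilon\in\mathcal C$, take $U$ from (24), and set $\xi=1+\epsilon\,u\circ\Phi^{-1}$ and $\omega=\sqrt\Omega/t_*$. Since $F_0=0$, the function $\xi$ solves (2). With $\phi=\omega t$, it is therefore a solution of (1) of period $2\pi/\omega$.

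The map $\Phi$ commutes with time reversal and fixes $(0,1)$. So $\xi$ is even in $t$, and $F_3=0$ gives $\xi(0,R)=1+\epsilon$.

By (24), both $\Phi-\mathrm{id}$ and $u-\varphi\cos\theta$ are $O(\epsilon^{4/5})$ in $C^1$, and $\Omega-\mu_n=O(\epsilon^{4/5})$. Since $\varphi\in C^{1,1}$, the expansions in property 2 follow. They show that the first time harmonic of $\xi$ is nonzero, so $2\pi/\omega$ is the least period.

It remains to check property 3. The functions $\partial_\phi^ku$ and $\partial_\phi^k\partial_Yu$ lie in $E_1$, so they are Lipschitz up to both endpoints. Also $dY/d(x^2)=1/(2AB)$ is Lipschitz. Hence every $\partial_t^k\xi$ is $C^{1,1}$ on the closed ball.

Smoothness for $0<x<R$ is part of the definition of the spaces $E_i$. Near the centre, (1) expresses $x^{-1}J_x$ as a smooth function of $(x^2,\xi,J,\xi_{tt})$, while
$$\xi^3(t,x)=3\int_0^1s^2J(t,sx)\,ds .$$
So if all time derivatives of $\xi$ and $J$ are $C^k$ functions of $x^2$, they are $C^{k+1}$ functions of $x^2$. By induction, $\xi$ is smooth at the centre.

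Finally, $J$ and $\partial_x(x\xi)$ are uniformly close to $1$, and the squared sound speed is $\gamma wJ^{1-\gamma}/(\alpha+1)$. Since $w(R)=0$ and $w'(R)<0$, the boundary is a physical vacuum at all times. This proves Theorem 5, and with it Theorem 1. ∎

## References

1. S. Alinhac, Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels, *Comm. PDE* 14 (1989).
2. M. Berti, P. Bolle, Cantor families of periodic solutions for completely resonant nonlinear wave equations, *Duke Math. J.* 134 (2006); arXiv:math/0410618.
3. S. Chandrasekhar, *An Introduction to the Study of Stellar Structure*, University of Chicago Press, 1939.
4. D. Coutand, S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, *Arch. Ration. Mech. Anal.* 206 (2012).
5. A. S. Eddington, On the pulsations of a gaseous star and the problem of the Cepheid variables, *Mon. Not. R. Astron. Soc.* 79 (1918).
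6. X. Gu, Z. Lei, Local well-posedness of the three dimensional compressible Euler–Poisson equations with physical vacuum, *J. Math. Pures Appl.* 105 (2016); arXiv:1405.4612.
7. M. Hadžić, J. Jang, A class of global solutions to the Euler–Poisson system, *Comm. Math. Phys.* 370 (2019); arXiv:1712.00124.
8. R. Hamilton, The inverse function theorem of Nash and Moser, *Bull. Amer. Math. Soc.* 7 (1982).
9. C.-H. Hsu, S.-S. Lin, T. Makino, C.-R. Yang, An application of Nash–Moser theorem to smooth solutions of one-dimensional compressible Euler equation with gravity, arXiv:1208.3732.
10. M. Ifrim, D. Tataru, The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach, *Ann. Inst. H. Poincaré C* 41 (2024).
11. G. Iooss, P. Plotnikov, J. Toland, Standing waves on an infinitely deep perfect fluid under gravity, *Arch. Ration. Mech. Anal.* 177 (2005).
12. J. Jang, Time-periodic approximations of the Euler–Poisson system near Lane–Emden stars, *Anal. PDE* 9 (2016), 1043–1078.
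13. J. Jang, N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, *Comm. Pure Appl. Math.* 68 (2015).
14. T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1976.
15. P. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations, *J. Math. Phys.* 5 (1964).
16. Z. Lin, Y. Wang, H. Zhu, Nonlinear stability of non-rotating gaseous stars, *Math. Ann.* 391 (2025).
17. T. Luo, Z. Xin, H. Zeng, Well-posedness for the motion of physical vacuum of the three-dimensional compressible Euler equations with or without self-gravitation, *Arch. Ration. Mech. Anal.* 213 (2014).
18. T. Makino, On spherically symmetric motions of a gaseous star governed by the Euler–Poisson equations, *Osaka J. Math.* 52 (2015); arXiv:1210.5769.
19. G. Rein, Non-linear stability of gaseous stars, *Arch. Ration. Mech. Anal.* 168 (2003).
20. G. Szegő, *Orthogonal Polynomials*, 4th ed., American Mathematical Society, 1975.
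21. B. Temple, R. Young, The nonlinear theory of sound, arXiv:2305.15623.
22. M. Yuen, Analytically periodic solutions to the 3-dimensional Euler–Poisson equations of gaseous stars with negative cosmological constant, arXiv:0901.0531.
23. E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, *Comm. Pure Appl. Math.* 28 (1975).
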